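# Isolated left orders force the first ℓ²-Betti number to vanish

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group with an isolated left order has vanishing first ℓ²-Betti number. No finiteness assumption is needed. Consequently, the space of left orders is a Cantor set for every left-orderable group of deficiency at least two, and for every non-abelian limit group. In particular, a one-relator group on three or more generators has no isolated left order, which answers a question of Alonso and Brum.

## 1. Introduction

The set $\mathcal{LO}(G)$ of left-invariant total orders on a group $G$ is a compact, totally disconnected space [Si]. An order $<$ is *isolated* if there is a finite set $S$ of positive elements such that $<$ is the only left order in which all elements of $S$ are positive. If $G$ is countable and left-orderable and has no isolated order, then $\mathcal{LO}(G)$ is a Cantor set.

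### Previous results

There are no isolated orders on non-abelian free groups (McCleary [Mc], Navas [Na]), on free products of nontrivial left-orderable groups (Rivas [Ri]), or on cyclic amalgams $F_n*_{\mathbb Z}F_m$ with $n+m\ge3$ (Alonso, Brum and Rivas [ABR]). Alonso and Brum [AB] proved the same for left-orderable groups of the following forms, where $n\geq 2$ and $w_i\in F_n$:

$$F_n*_{\mathbb Z}H,\qquad \langle F_n,t\mid tw_1t^{-1}=w_2\rangle,\qquad \langle F_n,t\mid tw_1tw_2tw_3\rangle .$$

They conjectured it for the relators $tw_1\cdots tw_k$ with $k\ge 4$. They also asked whether any one-relator group on three or more generators can have an isolated order [AB, Question 1]. To my knowledge, both problems have remained open.

Later, Alonso, Antolín, Brum and Rivas [AABR] showed that positive cones of non-abelian limit groups are not coarsely connected. This excludes those isolated orders that come from finitely generated positive cones. They remark that the perturbation method used to exclude all isolated orders becomes impractical for these groups.

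In other directions, the problem is settled for countable virtually solvable groups [RT]. The group $F_n\times\mathbb Z$ has an isolated order exactly when $n$ is even [MMRT].

### New results

Write $b_1^{(2)}$ for the first ℓ²-Betti number.

**Theorem A.** *Let $G$ be a group with an isolated left order. Then every finite subset of $G$ lies in a finitely generated subgroup $K$ with $b_1^{(2)}(K)=0$. In particular, $b_1^{(2)}(G)=0$.*

**Corollary B.** *None of the following groups, and no group commensurable with one of them, has an isolated left order.*

1. *Groups with a presentation having $k<\infty$ generators and at most $k-2$ relators.*
2. *Groups $G=(H*F_n)/\langle\!\langle r_1,\dots,r_m\rangle\!\rangle$ with $m<n$, where $H$ is any group whose image in $G$ is infinite.*
3. *Amalgams $A*_CB$ with $b_1^{(2)}(A)+b_1^{(2)}(B)>b_1^{(2)}(C)$, HNN extensions $A*_C$ with $b_1^{(2)}(A)>b_1^{(2)}(C)$, and free products of two infinite groups.*
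4. *Non-abelian limit groups.*

Torsion-free one-relator groups are left-orderable [Br]. Hence **$\mathcal{LO}(G)$ is a Cantor set for every torsion-free group $G=\langle x_1,\dots,x_k\mid r\rangle$ with $k\ge3$.** This answers the question of [AB] and proves their conjecture. Item 2 contains Theorem 1.1 of [AB], and item 1 contains Theorems 1.2 and 1.3.

The bound in item 1 is sharp, since $\langle x,y\mid x^2=y^3\rangle$ has an isolated order [DD]. The statement about commensurable groups is not automatic: $F_2\times \mathbb Z$ has an isolated order, while its index-two subgroup $F_3\times\mathbb Z$ has none. The latter group also shows that the converse of Theorem A fails.

One step of the proof also extends the results of [AABR] on free products and limit groups.

**Theorem C.** *If $G$ is finitely generated and $b_1^{(2)}(G)>0$, then no left order on $G$ has a coarsely connected positive cone.*

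### Method and credit

We do not perturb actions on the line. Instead we look for an equivariant ultrametric on $G$, with values in an ordered set on which $G$ acts freely. Such an ultrametric describes a tree. Traversing the tree from left to right and from right to left gives two different left orders close to the given one (§3). Section 2 shows that the only obstruction to finding the ultrametric is a finite "triangular" configuration. Section 4 shows that such a configuration forces $b_1^{(2)}$ to vanish.

The main new ingredient is Proposition 2.1. It is modelled on the duality for tropical linear systems over $\mathbb R$ [AGG, GP]. Ordering a group through a planar tree is a known idea; see [DS, BMRT]. The orthogonalisation argument in §4 is due to Linnell [Li]. Extremal edges of cycles are used in related ways by Mineyev [Mi] and by Poulin and Wróbel [PW].

### Conventions

An *ordered $G$-set* is a totally ordered set with an order-preserving action of $G$. It is *free* if all stabilisers are trivial. Adjoined points $\pm\infty$ are fixed by $G$.

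If $G$ is left-ordered, we order $G\times\mathbb Z$ lexicographically, comparing first coordinates first, and let $G$ act on the first coordinate. This makes $G\times \mathbb Z$ a free ordered $G$-set.

## 2. An alternative for equivariant systems

A *system* over a group $G$ is a pair $(E,\mathcal R)$. Here $E$ is a free $G$-set, and $\mathcal R$ is a $G$-invariant family of nonempty finite subsets of $E$, called *rows*. The system has *finite type* if $E$ and $\mathcal R$ both have finitely many orbits.

Let $w$ be a map into a totally ordered set, defined at least on a row $R$. An element $e\in R$ *leads $R$ for $w$* if $w(e)<w(f)$ for all $f\in R\setminus\{e\}$.

**Definition.** Let $(E,\mathcal R)$ be a system over a left-ordered group $G$.

- A *balanced map* is an equivariant map $v:E\to\Omega\cup\{\infty\}$, where $\Omega$ is a free ordered $G$-set, such that on every row the minimum of $v$ is either $\infty$ or attained at least twice.
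- A *triangular set* is a nonempty invariant subset $A\subseteq E$ with finitely many orbits that admits an equivariant map $w:A\to G\times\mathbb Z$ for which every element of $A$ leads some row contained in $A$.

**Proposition 2.1.** *Let $(E,\mathcal R)$ be a system over a nontrivial left-ordered group $(G,<)$. Let $Y\subseteq E$ be a nonempty invariant subset with finitely many orbits, and let $\ell:Y\to G$ be equivariant. Suppose that no triangular set contains $Y$.*

*Then there are a free ordered $G$-set $\Omega$, containing $(G,<)$ as an ordered $G$-subset, and a balanced map $v:E\to\Omega\cup\{\infty\}$ such that*

$$v\ge \ell \text{ on } Y,\qquad v(y_0)=\ell(y_0)\text{ for some }y_0\in Y.$$

We first treat systems of finite type, by induction over all groups simultaneously. Consider two statements.

- **(I$_n$)** Proposition 2.1 holds for all systems of finite type in which $E$ has at most $n$ orbits.
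- **(II$_n$)** Let $(E,\mathcal R)$ be a system of finite type over a nontrivial left-ordered group. If $E$ has at most $n$ orbits and contains no triangular set, then there is a balanced map that never takes the value $\infty$.

Statement (II$_0$) is trivial.

### 2.1. (I$_n$) implies (II$_n$)

We use induction on the number of orbits of $E$, and may assume $E\neq\emptyset$. Apply (I$_n$) with $Y=E$ and any equivariant $\ell$. Such an $\ell$ exists because $E$ is free. We obtain a balanced map $v_1:E\to\Omega_1\cup\{\infty\}$ that is not identically $\infty$.

The set $E'=v_1^{-1}(\infty)$, together with the rows contained in it, is a system with fewer orbits and no triangular set. So it has a balanced map $v_2:E'\to\Omega_2$.

Order $\Omega_1\sqcup\Omega_2$ by placing $\Omega_1$ below $\Omega_2$. Put $v=v_1$ on $E\setminus E'$ and $v=v_2$ on $E'$. On a row contained in $E'$, the minimum of $v$ is attained twice because $v_2$ is balanced. On any other row, it is attained twice because $v_1$ is balanced. ∎

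### 2.2. (II$_{n-1}$) implies (I$_n$)

Assume the hypotheses of (I$_n$). We first construct a map with values in the initial segments of $G$. The action on initial segments need not be free, and we use the induction hypothesis to repair this.

**Step 1: a map to initial segments.** Define $\lambda(y)=(\ell(y),0)$ for $y\in Y$, and $\lambda(e)=-\infty$ for $e\notin Y$. Call an equivariant map

$$w:E\to (G\times\mathbb Z)\cup\{-\infty\}$$

*admissible* if $w\ge\lambda$ and every $e$ with $w(e)>\lambda(e)$ leads some row for $w$. The map $\lambda$ is admissible. We will use the following immediate fact.

> **(M)** If $e$ leads $R$ for $w$, and $w'\ge w$ with $w'(e)=w(e)$, then $e$ leads $R$ for $w'$.

By (M), the pointwise maximum of finitely many admissible maps is admissible.

There is $y_0\in Y$ such that $w(y_0)=\lambda(y_0)$ for every admissible $w$. Otherwise, taking a maximum over representatives of the orbits in $Y$, we would find an admissible $w$ with $w>\lambda$ on all of $Y$. Every element of $A=\{e:w(e)>-\infty\}$ would then lead a row, and this row would necessarily lie in $A$. So $A$ would be a triangular set containing $Y$.

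Let $\mathcal D$ be the set of initial segments of $G$, including $\emptyset$ and $G$. Under inclusion it is an ordered $G$-set. Write $[g]=\{x\in G:x\le g\}$. The segments $[g]$ form a single free orbit. They differ from $G$, because a nontrivial left-ordered group has no largest element.

Define an equivariant map $c:E\to\mathcal D$ by

$$c(e)=\{g\in G:\ (g,k)\le w(e)\text{ for some }k\in\mathbb Z\text{ and some admissible }w\}.$$

Then

$$c(y)\supseteq[\ell(y)]\quad(y\in Y),\qquad c(y_0)=[\ell(y_0)].\tag{1}$$

**Step 2: the local systems.** Fix $D\in\mathcal D\setminus\{G\}$, and let $H=H_D$ be its stabiliser. Put

$$E_D=c^{-1}(D),\qquad \mathcal R_D=\{R\cap E_D:\ R\in\mathcal R,\ \min_{e\in R}c(e)=D\}.$$

An element of $G$ carrying one element of $E_D$ to another lies in $H$. So does an element carrying one row with $c$-minimum $D$ to another. Hence $(E_D,\mathcal R_D)$ is a system of finite type over $H$.

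If $H\neq1$, then $D$ is not of the form $[g]$. By (1), $E_D$ then misses the orbit of $y_0$. Thus

$$H\ne 1\ \Longrightarrow\ E_D\text{ has at most }n-1\text{ orbits under }H.\tag{2}$$

Next we choose a left order on $H$. The set $U=G\setminus D$ is nonempty and $H$-invariant. The sets $U_z=\{x\in U:x\le z\}$, for $z\in U$, are nonempty and nested, so some ultrafilter on $U$ contains all of them. Declare $h\prec h'$ if $hx<h'x$ for almost every $x$ with respect to this ultrafilter. This is a left order on $H$.

Since $\{x\in U:hx\le z\}=U_{h^{-1}z}$, this order has the following property.

> **(∗)** For every finite $F\subseteq H$ and every $z\in U$, there is $x\in U$ such that, for all $h,h'\in F$, we have $hx\le z$, and $h\prec h'$ if and only if $hx<h'x$.

**Claim.** *The system $(E_D,\mathcal R_D)$ over $(H,\prec)$ has no triangular set.*

*Proof.* Suppose that $A\subseteq E_D$ is triangular, by means of the $H$-equivariant map $\tau(e)=(h_e,k_e)\in H\times\mathbb Z$. Let $e_1,\dots,e_m$ represent the $H$-orbits in $A$. Choose rows $R_i\in\mathcal R$ with $c$-minimum $D$ such that $R_i\cap E_D\subseteq A$ and $e_i$ leads $R_i\cap E_D$ for $\tau$.

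Let $B=\bigcup_i(R_i\setminus E_D)$. This set is finite, and $c(f)\supsetneq D$ for every $f\in B$. So some $z\in U$ belongs to $c(f)$ for all $f\in B$. Taking a finite maximum, we find an admissible $w$ such that $w(f)$ has first coordinate at least $z$ for every $f\in B$. (If $B$ is empty, take any $z\in U$ and $w=\lambda$.)

The integers $k_e$ take finitely many values. So there is an integer $N$ with

$$(z,k_e-N)<w(f)\qquad(e\in A,\ f\in B).\tag{3}$$

Apply (∗) to $z$ and $F=\{h_e:e\in \bigcup_i (R_i\cap E_D)\}$ to obtain $x\in U$. Define $w'=w$ outside $GA$, and

$$w'(ge)=(gh_ex,\ k_e-N)\qquad(g\in G,\ e\in A).$$

This is well defined: if $ge=g'e'$ with $e,e'\in A$, then $g^{-1}g'\in H$, and $\tau$ is $H$-equivariant. The map $w'$ is $G$-equivariant.

For $e\in A$ we have $h_ex\in U$, whereas $w(e)$ is either $-\infty$ or has first coordinate in $c(e)=D$. Hence $w'>w$ on $GA$, and $w'\ge w\ge\lambda$ everywhere.

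We check that $e_i$ leads $R_i$ for $w'$. On $R_i\cap E_D$, the maps $w'$ and $\tau$ induce the same comparisons, by (∗). For $f\in R_i\setminus E_D$, property (∗) and inequality (3) give

$$w'(e_i)\le(z,k_{e_i}-N)<w(f)\le w'(f).$$

By equivariance, every element of $GA$ leads a row for $w'$. By (M), so does every $e\notin GA$ with $w'(e)>\lambda(e)$. Therefore $w'$ is admissible. This gives $h_{e_1}x\in c(e_1)=D$, contradicting $h_{e_1}x\in U$. The claim follows.

**Step 3: assembling the local solutions.** Choose one segment $D$ from each orbit in $\mathcal D\setminus\{G\}$. For each of them, choose a free ordered $H_D$-set $\Omega_D$ and a balanced map $v_D:E_D\to\Omega_D$ for $(E_D,\mathcal R_D)$, as follows.

- If $H_D\ne1$, use the Claim, (2) and (II$_{n-1}$).
- If $H_D=1$, let $\Omega_D$ be a single point. A one-element row would be a triangular set. So by the Claim every row of $\mathcal R_D$ has at least two elements, and the constant map is balanced.

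Form the $G$-set

$$\Omega=\bigsqcup_D G\times_{H_D}\Omega_D ,$$

and let $\pi:\Omega\to\mathcal D$ be the equivariant map sending $\Omega_D$ to $D$. Order the fibre over $gD$ by transporting the order of $\Omega_D$ by $g$. This does not depend on the choice of $g$ in its coset $gH_D$. Compare points of different fibres by their images under $\pi$.

This makes $\Omega$ an ordered $G$-set. It is free, because the stabiliser of a point of $\Omega_D$ lies in $H_D$, which acts freely on $\Omega_D$. Identify $g\in G$ with the unique point over $[g]$. This embeds $(G,<)$ in $\Omega$ as an ordered $G$-set.

Set $v(e)=\infty$ if $c(e)=G$. For each chosen $D$, set $v(ge)=g\,v_D(e)$ for $g\in G$ and $e\in E_D$. Then $v$ is well defined and equivariant, and $\pi(v(e))=c(e)$ whenever $v(e)\neq\infty$.

Let $R$ be a row on which $v$ is not identically $\infty$. After a translation, the $c$-minimum of $R$ is one of the chosen segments $D$. The minimum of $v$ on $R$ is then the minimum of $v_D$ on $R\cap E_D\in\mathcal R_D$, so it is attained at least twice. Thus $v$ is balanced.

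Finally, (1) gives $v\ge\ell$ on $Y$ and $v(y_0)=\ell(y_0)$. This proves (I$_n$). ∎

### 2.3. Arbitrary systems

Proposition 2.1 is now proved for systems of finite type. In general, let $I$ be the set of subsystems $(E_i,\mathcal R_i)$ of finite type with $Y\subseteq E_i$. It is directed by inclusion, and every element and every row belongs to some member of $I$.

A triangular set of a subsystem is triangular in $(E,\mathcal R)$. So for each $i\in I$ we obtain $\Omega_i$ and $v_i$ as in the proposition.

Take an ultrafilter on $I$ containing all the sets $\{j:j\ge i\}$, and let $\Omega$ be the ultraproduct of the $\Omega_i$. It is an ordered $G$-set containing $(G,<)$ diagonally. It is free, since each $g\ne1$ moves every point of every $\Omega_i$. The ultraproduct of the sets $\Omega_i\cup\{\infty\}$ is $\Omega\cup\{\infty\}$.

For $e\in E$, the value $v_i(e)$ is defined for almost every $i$. Let $v(e)$ be the class of $(v_i(e))_i$. Each row is finite and belongs to almost every $\mathcal R_i$, so $v$ is balanced. Clearly $v\ge\ell$ on $Y$. Since $Y$ has finitely many orbits, there is one orbit on which $v_i=\ell$ for almost every $i$, and $v=\ell$ on that orbit. This completes the proof of Proposition 2.1. ∎

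## 3. Two orders from an ultrametric

In this section, $1$ denotes the identity of $G$, also when it is regarded as a point of $\Omega$.

**Lemma 3.1.** *Let $(G,<)$ be a left-ordered group, contained as an ordered $G$-subset in a free ordered $G$-set $\Omega$. Let $u:G\times G\to\Omega\cup\{\infty\}$ be symmetric and satisfy*

$$u(g,g)=\infty,\qquad u(kg,kh)=k\,u(g,h),\qquad u(g,k)\ge\min\{u(g,h),u(h,k)\}$$

*for all $g,h,k\in G$. Let $S$ be a set of positive elements with $u(1,s)\ge1$ for all $s\in S$. Suppose that $u(a,b)=1$ for some $a,b\in S$.*

*Then $G$ has two distinct left orders in which every element of $S$ is positive.*

*Proof.* For $\omega\in\Omega$, the condition $u(g,h)>\omega$ defines an equivalence relation on $G$. Let $Q_\omega$ be its set of classes. Left multiplication by $k$ induces a bijection $Q_\omega\to Q_{k\omega}$.

Since $\Omega$ is free, we can totally order the sets $Q_\omega$ so that all these bijections preserve order: choose an order for one $\omega$ in each orbit and transport it. Then adjoin a new least element $*$ to each $Q_\omega$.

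For $g\in G$ and $\omega\in\Omega$, put

$$\varphi_g(\omega)=\begin{cases}\text{the class of }g\text{ in }Q_\omega,&\omega<g,\\ *,&\omega\ge g.\end{cases}$$

Let $g\ne h$ and $m=\min\{g,h,u(g,h)\}\in\Omega$. The functions $\varphi_g$ and $\varphi_h$ agree at every $\omega<m$. They differ at $m$:

- if $m=\min\{g,h\}$, exactly one of the two values is $*$;
- otherwise $m=u(g,h)<\min\{g,h\}$, and the values are two different classes.

So any two of these functions have a first point of difference. Define

$$g<'h\iff\varphi_g(m)<\varphi_h(m).$$

This relation is transitive. Indeed, suppose that $g<'h$ and $h<'k$, with first differences at $m_1$ and $m_2$. Then $\varphi_g$ and $\varphi_k$ agree below $\min\{m_1,m_2\}$, and $\varphi_g<\varphi_k$ at that point. Thus $<'$ is a total order. It is left-invariant because the construction is equivariant.

For $s\in S$, the first difference between $\varphi_1$ and $\varphi_s$ is at $1$, and $\varphi_1(1)=*$. Hence $1<'s$.

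Now reverse the order of every $Q_\omega$, still keeping $*$ least. The same construction gives a left order $<''$ in which $S$ is again positive. Since $u(a,b)=1<\min\{a,b\}$, both orders compare $a$ and $b$ through their distinct classes in $Q_1$. So the two orders compare $a$ and $b$ oppositely. ∎

## 4. A vanishing criterion

We use Lück's definition $b_i^{(2)}(G)=\dim_{\mathcal N(G)}H_i(G;\mathcal N(G))$, where $\mathcal N(G)$ is the group von Neumann algebra. The following standard facts are in [Lü, Chapter 6].

- **(L1)** Dimension is additive on short exact sequences. A directed colimit of modules of dimension zero has dimension zero.
- **(L2)** If $K\le G$, then $\dim_{\mathcal N(G)}H_i(K;\mathcal N(G))=b_i^{(2)}(K)$. If $K$ is infinite, then $b_0^{(2)}(K)=0$. If $K$ has finite index, then $b_i^{(2)}(K)=[G:K]\,b_i^{(2)}(G)$.
- **(L3)** The ℓ²-Betti numbers of a free cocompact $K$-CW complex are the von Neumann dimensions of its reduced ℓ²-homology.

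Let $G$ be left-ordered, and regard the two-element subsets of $G$ as the edges of the complete graph on $G$. Each edge can be written uniquely as $\{g,gt\}$ with $t>1$. We call $t$ its *label* and orient the edge from $g$ to $gt$. The group acts freely on edges and preserves orientations. Two edges are in the same orbit exactly when they have the same label.

**Lemma 4.1.** *Let $X$ be a finite set of positive elements of $G$, let $a\in X$, and put $K=\langle X\rangle$. Let $\Gamma$ be the Cayley graph of $(K,X)$, and let $A$ be the set of its edges with label different from $a$.*

*Suppose that $w:A\to G\times\mathbb Z$ is $K$-equivariant, and that each $e\in A$ lies on a simple cycle $C_e$ of $\Gamma$ such that $w(e)<w(f)$ for every other edge $f\in A$ of $C_e$. Then $b_1^{(2)}(K)=0$.*

*Proof.* Since $K$ acts freely on $A$, we may choose the cycles, with orientations, so that $C_{ke}=kC_e$. Let $z_e$ be the $1$-chain of $C_e$, regarded as a vector in the Hilbert space $C_1^{(2)}(\Gamma)\cong\ell^2(K)^{|X|}$. Let $Z$ be the closed span of all the $z_e$.

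Order $A$ by the values of $w$, breaking ties by a fixed ordering of the labels. Distinct edges with the same label have distinct $w$-values, since $K$ acts freely on $G\times\mathbb Z$. So we obtain a $K$-invariant total order $\lhd$ on $A$.

Let $Z_e$ be the closed span of $\{z_f:e\lhd f\}$. If $e\lhd f$, then $e\neq f$ and $w(e)\le w(f)$, so $e$ does not lie on $C_f$. Thus every vector in $Z_e$ has $e$-coordinate $0$. The $e$-coordinate of $z_e$ is $\pm1$, so $z_e\notin Z_e$.

Let $\xi_e\in Z$ be the component of $z_e$ orthogonal to $Z_e$, normalised to have length one. Then $\xi_{ke}=k\xi_e$. If $e\lhd f$, then $\xi_f\in Z_e$, so $\xi_e\perp\xi_f$. Hence $Z$ contains an equivariant isometric copy of $\ell^2(A)\cong\ell^2(K)^{|X|-1}$, and

$$\dim_K Z\ge|X|-1.$$

Since $K$ is infinite and $\Gamma$ is connected, the boundary map $\partial_1:C_1^{(2)}(\Gamma)\to\ell^2(K)$ has dense image. So $\dim_K\ker\partial_1=|X|-1$.

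Attach a $2$-cell to $\Gamma$ along $C_e$ for each $e\in A$. This gives a connected, free, cocompact $K$-complex $W$. By (L3),

$$b_1^{(2)}(W)=\dim_K\ker\partial_1-\dim_KZ\le0.$$

A contractible free $K$-complex can be obtained from $W$ by attaching cells of dimension at least two. Hence $H_1(K;\mathcal N(K))$ is a quotient of the corresponding homology module of $W$, and $b_1^{(2)}(K)=0$. ∎

## 5. Proofs of the main results

### Proof of Theorem A

We may assume that $G\ne1$. Let $<$ be the only left order in which the finite set $S$ is positive, and let $F\subseteq G$ be finite. By adding positive elements to $S$, we may assume that $|S|\ge2$ and $F\subseteq\langle S\rangle$. Fix $a\in S$.

Define a system over $G$ as follows.

- $E$ is the set of edges of the complete graph on $G$ whose label is not $a$.
- Each triangle of the complete graph gives a row, consisting of those of its edges that lie in $E$. The row is nonempty, because the edges labelled $a$ form disjoint lines.

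Let $Y\subseteq E$ be the set of edges with label in $S\setminus\{a\}$. For such a label $s$, put $\ell(\{g,gs\})=g$.

Suppose that no triangular set contains $Y$. Take $\Omega$, $v$ and $y_0$ from Proposition 2.1. Define $u(g,h)=v(\{g,h\})$ if $\{g,h\}\in E$, and $u(g,h)=\infty$ otherwise. Then $u$ is symmetric and equivariant, and $u(g,g)=\infty$.

Since $v$ is balanced, the least of the three values of $u$ on the edges of any triangle occurs at least twice. This gives

$$u(g,k)\ge\min\{u(g,h),u(h,k)\}$$

for distinct $g,h,k$. The inequality is trivial when two of them coincide.

We have $u(1,a)=\infty$, and $u(1,s)\ge1$ for all $s\in S$. After translating $y_0$, we have $u(1,b)=1$ for some $b\in S\setminus\{a\}$. The triangle $\{1,a,b\}$ then forces $u(a,b)=1$. Lemma 3.1 now gives two distinct left orders in which $S$ is positive, which is a contradiction.

So there is a triangular set $A\supseteq Y$, with associated map $w:A\to G\times\mathbb Z$. Let $X$ consist of $a$ and the finitely many labels of edges in $A$. Put $K=\langle X\rangle$. Since $S\subseteq X$, we have $F\subseteq K$.

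The edges of the Cayley graph $\Gamma$ of $(K,X)$ with label different from $a$ are exactly the edges of $A$ with endpoints in $K$. Such an edge $e$ leads a row contained in $A$. A triangle defining this row contains $e$ and has all its labels in $X$, so it is a simple cycle of $\Gamma$. Lemma 4.1 therefore applies to the restriction of $w$, and $b_1^{(2)}(K)=0$.

It follows that $G$ is the directed union of its finitely generated subgroups $K$ with $b_1^{(2)}(K)=0$. The module $H_1(G;\mathcal N(G))$ is the directed colimit of the modules $H_1(K;\mathcal N(G))$. By (L1) and (L2), $b_1^{(2)}(G)=0$. ∎

### Proof of Corollary B

By Theorem A and (L2), it suffices to show that $b_1^{(2)}(G)>0$ in each case. These estimates are standard, and we include them for completeness. All homology has coefficients in $\mathcal N(G)$.

*Item 2.* Attach $n$ loops and $m$ two-cells to a classifying space $M_0$ of $H$, to obtain a complex $M$ with fundamental group $G$. Consider the exact sequence

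$$H_1(M)\to H_1(M,M_0)\to H_0(M_0).$$

The first term is $H_1(G)$. The second is the cokernel of a map $\mathcal N(G)^m\to\mathcal N(G)^n$, so it has dimension at least $n-m$. The third is $H_0$ of the image of $H$ in $G$, so it has dimension zero by (L2). Hence $b_1^{(2)}(G)\ge n-m>0$.

*Item 1.* The abelianisation of $G$ is infinite, so some generator has infinite order. Apply item 2 with $H$ the infinite cyclic group on that generator and $n=k-1$.

*Item 3.* For $G=A*_CB$, the Mayer–Vietoris sequence

$$H_1(C)\to H_1(A)\oplus H_1(B)\to H_1(G)\to H_0(C)\to H_0(A)\oplus H_0(B)$$

gives $b_1^{(2)}(A)+b_1^{(2)}(B)\le b_1^{(2)}(C)+b_1^{(2)}(G)$. When $C=1$ and $A,B$ are infinite, it also gives $b_1^{(2)}(G)\ge1$.

For $G=A*_C$, the exact sequence $H_1(C)\to H_1(A)\to H_1(G)$ gives $b_1^{(2)}(A)\le b_1^{(2)}(C)+b_1^{(2)}(G)$.

*Item 4.* Non-abelian limit groups have positive first ℓ²-Betti number, by Pichot [Pi]. ∎

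### Proof of Theorem C

Suppose that the positive cone $P$ of some left order is coarsely connected. This means that, for some $r\ge1$, any two elements of $P$ are joined by a sequence in $P$ whose consecutive terms are at word distance at most $r$.

Let $X$ be the set of positive elements of word length at most $r$. Then $X$ generates $G$, and $P$ spans a connected subgraph of the Cayley graph of $(G,X)$.

Fix $a\in X$, and put $w(\{g,gt\})=(g,0)$ for $t\in X\setminus\{a\}$. For each such $t$, join $t$ to $a$ by a simple path in $P$. Close this path with the edges $\{1,a\}$ and $\{1,t\}$. Every edge of the path has larger $w$-value than $\{1,t\}$, unless it is labelled $a$.

These cycles and their translates satisfy the hypothesis of Lemma 4.1. Hence $b_1^{(2)}(G)=0$, contrary to assumption. ∎
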